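\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sone}{\mathbb{S}^1}

\begin{document}

\title{Discontinuity of the Lyapunov Exponent in Smooth Quasi-Periodic Cocycles: A Short Proof for All Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wang and You proved that, over a circle rotation of bounded type, the Lyapunov exponent has points of discontinuity in $C^l(\Sone,SL(2,\RR))$ for every $0\le l\le\infty$. We give a short, self-contained proof that works for every irrational rotation. It produces a smooth Schr\"odinger cocycle with positive exponent which is a $C^\infty$ limit of Schr\"odinger cocycles with zero exponent. The approximating cocycles are defined through positive solutions of the Schr\"odinger equation, so their exponents are known exactly.
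\end{abstract}

\section{Introduction and Results}

Let $\Sone=\RR/\ZZ$, let $\omega$ be irrational, and write $Tx=x+\omega$. A continuous map $A:\Sone\to SL(2,\RR)$ defines a quasi-periodic cocycle over $T$, with iterates $A^n(x)=A(T^{n-1}x)\cdots A(x)$ and Lyapunov exponent
\[
L(A)=\lim_{n\to\infty}\frac1n\int_{\Sone}\log\|A^n(x)\|\,dx
=\inf_{n\ge1}\frac1n\int_{\Sone}\log\|A^n(x)\|\,dx .
\]
The Schr\"odinger cocycle with potential $v:\Sone\to\RR$ is
\[
S_v(x)=\begin{pmatrix}v(x)&-1\\1&0\end{pmatrix}.
\]
In the notation of \cite{WY1}, where the circle has length $2\pi$, this is $S_{-v,0}$.

As an infimum of continuous functions, $L$ is upper semicontinuous in the $C^0$ topology. Whether it is continuous depends on the regularity class. In $C^0$ it is discontinuous at every non-uniformly hyperbolic cocycle, by the work of Furman \cite{Fu} and Bochi \cite{Bo}. In the analytic class it is continuous for every irrational $\omega$; see Bourgain and Jitomirskaya \cite{BJ} and Jitomirskaya, Koslover and Schulteis \cite{JKS}.

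The first smooth examples of discontinuity are due to Wang and You \cite{WY1}, for $\omega$ of bounded type. They conjectured that the restriction on $\omega$ can be removed. For the same frequencies, they later found examples that are limits of cocycles with zero exponent \cite{WY2}, and Ge, Wang, You and Zhao \cite{GWYZ} found examples in the Gevrey classes $G^s$, $s>2$. Liang, Tao and You \cite{LTY} weakened the arithmetic condition. If $Q_n$ are the continued fraction denominators of $\omega$, they obtain $C^\infty$ examples when $\log Q_{n+1}=O(Q_n^{a})$ for some $a<1$, and $C^l$ examples with $l<\infty$ when $\log Q_{n+1}=O(Q_n)$. They ask whether $L$ is continuous in $C^l$ for the remaining frequencies \cite[Problem~3]{LTY}. Recently Xu and Zhang \cite{XZ} obtained discontinuity in the energy for a fixed Gevrey potential and Diophantine $\omega$.

These smooth constructions rest on Young's induction \cite{Y}. One follows the returns of orbits to shrinking critical intervals, and estimates the norms and the most contracted directions of long matrix products, together with their derivatives. The papers \cite{WY2,GWYZ,LTY} streamline the derivative estimates of \cite{WY1} but keep this scheme. Here we give a different proof, which uses no return times and no contracted directions. Its only arithmetic input is Dirichlet's approximation theorem.

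\begin{Theorem}\label{T1}
Let $\omega$ be any irrational number. There is $D\in C^\infty(\Sone,SL(2,\RR))$ such that, for every $0\le l\le\infty$, the Lyapunov exponent is discontinuous at $D$ in $C^l(\Sone,SL(2,\RR))$.
\end{Theorem}

\begin{Remark}
For $\omega$ of bounded type, this is the main theorem of \cite{WY1}. For general $\omega$ it confirms the conjecture in \cite[Remark~1.3]{WY1} for all irrational frequencies, and it answers \cite[Problem~3]{LTY} in the negative.
\end{Remark}

\begin{Remark}
Our examples are homotopic to the identity. The construction of \cite{WY1} also gives examples that are not, and we do not recover those. Nor do we address the Gevrey classes treated in \cite{GWYZ,LTY}.
\end{Remark}

We work directly in the Schr\"odinger class and prove the following stronger statement. For $\omega$ of bounded type it is the main result of \cite{WY2}, and it contains Theorem~2 of \cite{WY1}.

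\begin{Theorem}\label{T2}
Let $\omega$ be any irrational number and let $\lambda\ge1$. There are $v,\tilde v_n\in C^\infty(\Sone,\RR)$ such that $\tilde v_n\to v$ in $C^\infty$,
\[
L(S_v)\ge\lambda,\qquad\text{and}\qquad L(S_{\tilde v_n})=0\quad\text{for all }n.
\]
\end{Theorem}

Theorem \ref{T1} follows by taking $D=S_v$, since convergence in $C^\infty$ implies convergence in every $C^l$.

\medskip
\noindent{\it Outline of the proof of Theorem \ref{T2}.}
Suppose that the Schr\"odinger equation with potential $v$ has a positive solution $e^{jz}\psi(T^jx)$, with $z>0$. Then $L(S_v)=z$. Solving the inhomogeneous equation with a positive source gives a solution of the same form for a new potential $v-W$, with any prescribed exponent $\hat z\in[0,z)$. Moreover, $1/W$ is an explicit series of positive terms. So the exponents never have to be estimated, and the only task is to make $W$ small.

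Positivity gives polynomial bounds for the derivatives of $\log W$. To bound $W$ itself we use a source with two factors. The first forces the maximum of $W$ into a region where the old solution decays for a long time, and there a single term of the series is exponentially large. The second factor creates such a region for the new solution, so that the step can be repeated. Lowering the exponent slightly at each step gives a convergent sequence $A_n$ with $L(A_n)>\lambda$. Lowering it to $0$ in one step gives a sequence $\tilde A_n$ with the same limit.

The plan of building two sequences with a common limit comes from \cite{WY1}. So does the underlying mechanism, a near collision of the stable and unstable directions, which appears here as the decay of the positive solution. Lemmas \ref{Lexp} and \ref{Lstep} are forms of classical facts on positive solutions and variation of constants; see \cite{Te}. Obtaining non-uniform hyperbolicity as a limit of explicitly solvable systems goes back to Millionshchikov \cite{Mi}, and defining approximants through their conjugacies is in the spirit of Anosov and Katok \cite{AK}. For non-uniform hyperbolicity at the edge of the spectrum, see also \cite{He,Bj}.

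\medskip
Throughout, $\|h\|_l=\max_{0\le m\le l}\sup|h^{(m)}|$ for an integer $l\ge0$, and $\langle y\rangle=\operatorname{dist}(y,\ZZ)$. The letter $C$ denotes positive constants which may depend on $l$ and $\lambda$, but never on the step $n$.

\section{Some properties of positive solutions}

Let $\psi$ be a smooth positive function on $\Sone$ and let $z\ge0$. We say that the pair $(\psi,z)$ \emph{generates} the smooth positive potential
\[
v=\frac{e^z\,\psi\circ T+e^{-z}\,\psi\circ T^{-1}}{\psi}.
\]
Equivalently, for every $x$,
\begin{equation}\label{sol}
u_j=e^{jz}\psi(T^jx)\qquad\text{solves}\qquad u_{j+1}+u_{j-1}=v(T^jx)\,u_j,\quad j\in\ZZ .
\end{equation}

\begin{Lemma}\label{Lexp}
If $(\psi,z)$ generates $v$, then $L(S_v)=z$.
\end{Lemma}

\begin{proof}
Let
\[
B(x)=\begin{pmatrix}\psi(x)&0\\ e^{-z}\psi(T^{-1}x)&1/\psi(x)\end{pmatrix}\in SL(2,\RR).
\]
By \eqref{sol}, $S_v(x)$ maps the first column of $B(x)$ to $e^z$ times the first column of $B(Tx)$. Hence $B(Tx)^{-1}S_v(x)B(x)$ is upper triangular, with diagonal $(e^z,e^{-z})$ and a bounded corner entry. A product of $n$ such matrices has norm at least $e^{nz}$ and at most $O(ne^{nz})$.
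\end{proof}

The next lemma lowers the exponent to a prescribed value.

\begin{Lemma}\label{Lstep}
Let $(\psi,z)$ generate $v$, let $0\le\hat z<z$, and let $f$ be a smooth positive function on $\Sone$. With $u_j$ as in \eqref{sol} and $F_j=e^{j\hat z}f(T^jx)$, the formula
\begin{equation}\label{W}
\frac1{W(x)}=\sum_{k\ge0}\ \sum_{i\le k}t_{ik}(x),\qquad
t_{ik}=\frac{u_0\,u_i}{u_k\,u_{k+1}}\cdot\frac{F_i}{F_0},
\end{equation}
defines a smooth positive function $W$, and the pair $(f/W,\hat z)$ generates $v-W$.
\end{Lemma}

\begin{proof}
Each $t_{ik}$ is $e^{(z+\hat z)i-2zk}$ times a function whose $C^l$ norm is bounded independently of $i$ and $k$. Since $0<z+\hat z<2z$, the series converges in every $C^l$.

Fix $x$ and put
\[
w_k=\sum_{i\le k}u_iF_i,\qquad \hat u_j=u_j\sum_{k\ge j}\frac{w_k}{u_ku_{k+1}} .
\]
Replacing $x$ by $T^jx$ shifts the sequences $u$ and $F$ by $j$ and multiplies them by constants, which cancel in \eqref{W}. Therefore
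\[
\hat u_j=\frac{F_j}{W(T^jx)}=e^{j\hat z}\,(f/W)(T^jx).
\]
The definition of $\hat u_j$ gives $u_{j+1}\hat u_j-u_j\hat u_{j+1}=w_j$. Subtract the case $j=-1$ from the case $j=0$, use $u_1+u_{-1}=v(x)u_0$, and divide by $u_0$. The result is
\[
v(x)\hat u_0-\hat u_1-\hat u_{-1}=F_0=W(x)\hat u_0 ,
\]
which is the assertion.
\end{proof}

We shall always write the source in the form $f=e^{g+\phi}$ with $g,\phi$ smooth, and set
\[
\zeta=\hat z+\phi\circ T-\phi .
\]
Thus
\begin{equation}\label{F}
\log(F_i/F_0)=Z_i(x)+g(T^ix)-g(x),
\end{equation}
where $Z_i=\sum_{0\le j<i}\zeta\circ T^j$ for $i\ge0$ and $Z_i=-\sum_{i\le j<0}\zeta\circ T^j$ for $i<0$. The following estimate involves $\phi$ only through $\zeta$. This matters because our $\phi$ will be very large while $\zeta$ stays bounded.

\begin{Lemma}\label{Lder}
In Lemma \ref{Lstep}, suppose that $|\zeta|\le z-\delta$ for some $\delta>0$. Let $l\ge0$, and let $K\ge2$ be an upper bound for $z$, $\delta^{-1}$, $\|\log\psi\|_l$, $\|g\|_l$ and $\|\zeta\|_l$. Then, with $C$ depending only on $l$,
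\[
\|\log W\|_l\le K^C,\qquad \|W\|_l\le K^C\max W .
\]
\end{Lemma}

\begin{proof}
Put $t=1/W$ and $\nu=|i|+k$. At most $2\nu+1$ pairs $(i,k)$ share a given value of $\nu$. By \eqref{F},
\begin{equation}\label{logt}
\log t_{ik}=(i-2k-1)z+Z_i+r_{ik},
\end{equation}
where $r_{ik}$ is a signed sum of four translates of $\log\psi$ and two translates of $g$. In particular $\|r_{ik}\|_l\le6K$.

The quantity $(i-2k)z+|i|(z-\delta)$ is at most $-\delta k$ if $0\le i\le k$, and at most $-\delta\nu$ if $i<0$, because $\delta\le z$. In both cases it is at most $-\delta\nu/2$. Hence
\[
t_{ik}\le e^{6K-\nu/(2K)},\qquad\text{while}\qquad t\ge t_{00}=u_0/u_1\ge e^{-3K}.
\]
It follows that $e^{-3K}\le t\le K^Ce^{6K}$, so $\|\log W\|_0\le K^C$. It also follows that $t_{ik}/t\le e^{-\nu/(4K)}$ when $\nu\ge36K^2$. For smaller $\nu$ we use $t_{ik}/t\le1$.

By \eqref{logt}, the derivatives of $\log t_{ik}$ of orders $1,\dots,l$ are bounded by $(\nu+6)K$. So for $1\le m\le l$,
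\[
\frac{|t^{(m)}|}{t}\le CK^m\sum_{i,k}(\nu+6)^m\,\frac{t_{ik}}{t}\le K^C .
\]
Both $(\log W)^{(m)}$ and $W^{(m)}/W$ are universal polynomials in $t'/t,\dots,t^{(m)}/t$, and the lemma follows.
\end{proof}

\section{The construction of $A_n(x)$}

Fix $\lambda\ge1$ and set $z_n=\lambda(1+2^{-n})$. In this section we prove the following.

\begin{Proposition}\label{PA}
There are pairs $(\psi_n,z_n)$, $n\ge0$, generating potentials $v_n$, such that:
\begin{enumerate}
\item the cocycle $A_n=S_{v_n}$ has $L(A_n)=z_n>\lambda$;
\item for each $l$, we have $\|v_{n+1}-v_n\|_l\le2^{-n}$ for all large $n$.
\end{enumerate}
\end{Proposition}

\noindent{\it The scales.}
Dirichlet's theorem states that for every real $Q>1$ there are integers $p,q$ with $1\le q\le Q$ and $|q\omega-p|\le1/Q$. We choose integers $p_n,q_n$ inductively, and write
\[
\beta_n=q_n\omega-p_n\ne0,\qquad P_n=1/|\beta_n| .
\]
Let $q_0=1$ and let $p_0$ be the integer nearest to $\omega$, so that $P_0>2$. For $n\ge1$, apply Dirichlet's theorem with $Q=P_{n-1}^{\,n}$. Then
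\begin{equation}\label{scales}
1\le q_n\le P_{n-1}^{\,n}\le P_n,\qquad P_n\ge2^{n!}\ge2^n .
\end{equation}
Under $T$, the point $q_nx \bmod 1$ moves by the small step $\beta_n$. No upper bound on $P_n$ will be needed.

\medskip
\noindent{\it The sources.}
Fix a smooth function $b:\RR\to[0,1]$ which equals $1$ on $[-\frac1{16},\frac1{16}]$ and vanishes outside $[-\frac18,\frac18]$. Let $b_n$ be the $1$-periodic function equal to $b(2^ny)$ for $|y|\le\frac12$. Its mean $\bar b_n$ is at most $2^{-n-2}$. Let $\sigma_n$ be the $1$-periodic function with
\[
\sigma_n(0)=0,\qquad \sigma_n'=2\lambda(\bar b_n-b_n).
\]
It is a smoothed sawtooth, which rises slowly and falls steeply near $0$. Define
\[
g_n(x)=\lambda\beta_n^{-2}\cos(2\pi q_nx),\qquad \phi_n(x)=\beta_n^{-1}\sigma_n(q_nx),
\]
and, for $n\ge1$,
\[
\zeta_n(x)=z_n+\phi_n(Tx)-\phi_n(x)=z_n+\int_0^1\sigma_n'(q_nx+s\beta_n)\,ds .
\]
Since $-2\lambda\le\sigma_n'\le\lambda2^{-n-1}$ and $z_{n-1}-z_n=\lambda2^{-n}$, we have
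\begin{equation}\label{gap}
|\zeta_n|\le z_{n-1}-2^{-n-1}.
\end{equation}
Since $\sigma_n'(y)\le\lambda(2^{-n-1}-2)$ for $\langle y\rangle\le2^{-n-4}$, we have for $n\ge2$
\begin{equation}\label{dip}
\zeta_n(x)\le-\tfrac12\qquad\text{if}\quad\langle q_nx\rangle+|\beta_n|\le2^{-n-4}.
\end{equation}
Finally, $\|\sigma_n'\|_l\le C2^{nl}$ and \eqref{scales} give
\begin{equation}\label{norms}
\|g_n\|_l+\|\phi_n\|_l\le P_n^C,\qquad \|\zeta_n\|_l\le P_{n-1}^C\,q_n^l .
\end{equation}

\medskip
\noindent{\it The recursion.}
Start with $\psi_0=1$, so that $v_0=2\cosh2\lambda\le e^{3\lambda}$. For $n\ge1$, apply Lemma \ref{Lstep} to $(\psi_{n-1},z_{n-1})$ with
\[
\hat z=z_n,\qquad g=g_{n-1},\qquad\phi=\phi_n,\qquad\text{and hence}\quad\zeta=\zeta_n .
\]
Call the resulting function $W_n$. The new pair $(\psi_n,z_n)$ and its potential are given by
\begin{equation}\label{rec}
\log\psi_n=g_{n-1}+\phi_n-\log W_n,\qquad v_n=v_{n-1}-W_n .
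\end{equation}
In particular $0<v_n\le e^{3\lambda}$ for all $n$. Two estimates remain: one for the derivatives of $W_n$ and one for its size.

\begin{Lemma}\label{Lpoly}
For each $l\ge0$ and all $n\ge1$,
\[
\|\log\psi_n\|_l\le P_n^C,\qquad \|\log W_n\|_0\le P_{n-1}^C,\qquad \|W_n\|_l\le P_{n-1}^{Cn}\max W_n .
\]
\end{Lemma}

\begin{proof}
Fix $l$, and let $a_n$ be the least number $\ge1$ with $\|\log\psi_n\|_l\le P_n^{a_n}$. By \eqref{scales}, \eqref{gap} and \eqref{norms}, Lemma \ref{Lder} applies at step $n$ with $\delta=2^{-n-1}$ and
\[
K=K_n=P_{n-1}^{\,a_{n-1}+C}\,q_n^l .
\]
By \eqref{scales}, $K_n\le P_n^{\,C+a_{n-1}/n}$. Hence \eqref{norms} and \eqref{rec} give
\[
a_n\le C\,(1+a_{n-1}/n).
\]
For $n\ge2C$ this implies $a_n\le C+a_{n-1}/2$, so the sequence $a_n$ is bounded. This is the first estimate. It shows that $K_n\le P_{n-1}^Cq_n^l$, which equals $P_{n-1}^C$ when $l=0$ and is at most $P_{n-1}^{Cn}$ in general. The other two estimates now follow from Lemma \ref{Lder}.
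\end{proof}

\begin{Lemma}\label{Lsmall}
The following holds for all large $n$. Let $W$ be obtained by applying Lemma \ref{Lstep} to $(\psi_n,z_n)$, with $g=g_n$ and with any $\hat z$ and $\phi$ for which $|\zeta|\le z_n$. Then
\[
\max W\le e^{-\sqrt{P_n}/2}.
\]
\end{Lemma}

\begin{proof}
Let $x$ be a maximum point of $W$, and put $\theta=\langle q_nx\rangle$ and $\beta=|\beta_n|$.

We first show that $\theta<\beta$. Suppose instead that $\beta\le\theta\le\frac12$. Then $\langle q_nT^jx\rangle=\theta-\beta$ for one of $j=\pm1$. For this $j$,
\[
g_n(T^jx)-g_n(x)=2\lambda\beta^{-2}\sin\big(\pi(2\theta-\beta)\big)\sin(\pi\beta)
\ge2\lambda\beta^{-2}\sin^2(\pi\beta)\ge8\lambda .
\]
Since $|\zeta|\le2\lambda$, \eqref{F} gives $F_j\ge e^{6\lambda}F_0$. On the other hand, the positive sequence $\hat u_i=F_i/W(T^ix)$ satisfies
\[
\hat u_1+\hat u_{-1}=\big(v_n(x)-W(x)\big)\hat u_0\le e^{3\lambda}\hat u_0 .
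\]
Hence $W(T^jx)=F_j/\hat u_j\ge e^{3\lambda}W(x)$, which contradicts the choice of $x$.

We now find one large term in the series \eqref{W} at $x$. Let $k=\lceil\sqrt{P_n}\,\rceil$. For $0\le i\le k$ and large $n$, the bound $\theta<\beta$ and \eqref{scales} give
\[
\langle q_nT^ix\rangle+\beta\le(k+2)/P_n\le2^{-n-4}.
\]
So $\zeta_n(T^ix)\le-\frac12$ by \eqref{dip}. Write $\log\psi_n=\phi_n+h$, where $h=g_{n-1}-\log W_n$. By \eqref{norms}, Lemma \ref{Lpoly} and \eqref{scales},
\[
\|h\|_0\le P_{n-1}^C\le P_n^{C/n}.
\]
Thus the solution $u_j=e^{jz_n}\psi_n(T^jx)$ satisfies, for $j=k$ and $j=k+1$,
\[
\log\frac{u_j}{u_0}=\sum_{i=0}^{j-1}\zeta_n(T^ix)+h(T^jx)-h(x)\le-\frac k2+2P_n^{C/n}.
\]
All terms of \eqref{W} are positive, so for large $n$
\[
\frac1{W(x)}\ge t_{0k}=\frac{u_0^2}{u_ku_{k+1}}\ge\exp\big(k-4P_n^{C/n}\big)\ge e^{\sqrt{P_n}/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{PA}]
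Property 1 is Lemma \ref{Lexp}. By \eqref{gap}, Lemma \ref{Lsmall} applies to $W_{n+1}$. Together with Lemma \ref{Lpoly}, it gives for large $n$
\[
\|v_{n+1}-v_n\|_l=\|W_{n+1}\|_l\le P_n^{C(n+1)}e^{-\sqrt{P_n}/2}.
\]
Since $n\le\log_2P_n$, the first factor on the right is at most $\exp(C\log^2P_n)$. So the product is eventually less than $1/P_n\le2^{-n}$.
\end{proof}

\section{The construction of $\tilde A_n(x)$}

The second sequence comes from the same step, with target exponent $0$.

\begin{Proposition}\label{PB}
There are smooth potentials $\tilde v_n$ such that:
\begin{enumerate}
\item the cocycle $\tilde A_n=S_{\tilde v_n}$ has $L(\tilde A_n)=0$;
\item for each $l$, we have $\|\tilde v_n-v_n\|_l\to0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Apply Lemma \ref{Lstep} to $(\psi_n,z_n)$ with $\hat z=0$, $g=g_n$ and $\phi=0$, so that $\zeta=0$. Call the resulting function $\tilde W_n$ and put $\tilde v_n=v_n-\tilde W_n$. This potential is generated by $(e^{g_n}/\tilde W_n,0)$, so $L(\tilde A_n)=0$ by Lemma \ref{Lexp}.

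By \eqref{norms} and Lemma \ref{Lpoly}, Lemma \ref{Lder} applies with $\delta=1$ and $K=P_n^C$. Together with Lemma \ref{Lsmall}, it gives for large $n$
\[
\|\tilde W_n\|_l\le P_n^Ce^{-\sqrt{P_n}/2},
\]
and the right side tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{PA}, the potentials $v_n$ converge in $C^\infty$ to some $v$. Upper semicontinuity gives $L(S_v)\ge\lim L(A_n)=\lambda$. By Proposition \ref{PB}, the potentials $\tilde v_n$ also converge to $v$ in $C^\infty$, and $L(S_{\tilde v_n})=0$ for all $n$.
\end{proof}

\end{document}
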